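\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\rad}{rad}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}
\parindent0em
\setlength\parskip{.1cm}
\title{Odd Rasmussen invariants from elliptic curves}
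\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We associate to every real elliptic curve an integer valued homomorphism on the smooth concordance group, which is an analogue of Rasmussen's invariant for odd Khovanov homology in characteristic $0$. Lee's deformation is replaced by a spectral sequence converging to a space of theta functions, and Lee's generator by a cone in this space. A calculation for pretzel knots shows that infinitely many of these homomorphisms are linearly independent on knots with trivial Alexander polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Rasmussen \cite{Ras} used Lee's spectral sequence \cite{Lee} to single out a quantum degree $s(K)$ in the Khovanov homology of a knot, and showed that $s$ is a homomorphism on the smooth concordance group $\mathcal{C}$. This construction does not apply to the odd Khovanov homology of Ozsv\'ath, Rasmussen, and Szab\'o \cite{ORS}. Sch\"utz \cite[\S 9]{Sch} points to a concrete obstacle: Shumakovitch \cite{Shu} found \emph{zero-omitting} knots, whose rational odd homology vanishes in homological degree $0$.

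Odd Khovanov homology has nevertheless led to concordance invariants, through its agreement with the even theory modulo $2$. We mention the refinements of $s$ by Sarkar, Scaduto, and Stoffregen \cite{SSS}, which are computed in \cite{Sch}, the local equivalence group of \cite{DLS}, and the homomorphisms recently extracted from this group by Lipshitz \cite{Lip}. All of these use the even Bar-Natan complex. Invariants over other fields are asked for in \cite[\S 5.7]{SSS}.

Our goal is an odd Rasmussen invariant in characteristic $0$, which makes no use of the even theory. It turns out that there is one for each real elliptic curve. We write $\sigma$ for the signature, with the positive trefoil having $\sigma=-2$, and call a real elliptic curve \emph{rectangular} if all of its points of order $2$ are real.

\begin{theorem}\label{thm:main}
Let $E$ be an elliptic curve over $\R$. There is a homomorphism $s_E\colon \mathcal{C}\to 2\Z$ with the following properties.
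\begin{enumerate}
\item The reduced rational odd Khovanov homology of any knot $K$ is non-zero in quantum degree $s_E(K)$ and homological degree $h_E(K)=(s_E(K)+\sigma(K))/2$.
\item Let $E$ be rectangular. Then $s_E=-\sigma$ on alternating knots. If $K_1$ and $K_2$ are joined by a connected oriented cobordism of genus $g$, and $\sigma(K_2)-\sigma(K_1)=2g$, then $s_E(K_1)-s_E(K_2)\leq 2g$.
\item Write $E$ as $y^2=(x-e_1)(x-e_2)(x-e_3)$ with $e_i\in\C$. For odd $c\geq 3$ let $K_c$ be the pretzel knot $P(2c-1,2c+1,-c)$, in the chirality with $4c$ positive crossings. Then $s_E(K_c)\leq 8c$, with equality if and only if
\[
(e_1-e_2)^c+(e_2-e_3)^c+(e_3-e_1)^c\neq 0.
\]
\end{enumerate}
\end{theorem}

By (1), every zero-omitting knot has infinite order in $\mathcal{C}$. From (3) we deduce in Corollary \ref{cor:rank} that the $s_E$ span a group of infinite rank, and that they split off a $\Z^\infty$-summand from the group of topologically slice knots. Since $K_c$ has genus $1$, the inequality in (2) fails without the hypothesis on the signature. So $s_E$ is not a bound for the slice genus. For the same reason it is not a linear combination of Rasmussen invariants, signatures, $\tau$, and $\Upsilon$.

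Summands of this kind are known from Floer homology \cite{OSS,KP}. The knots $K_c$ were shown to be independent by Endo \cite{End}, and their branched double covers span the summand of the homology cobordism group found in \cite{DHST}. What is new here are the homomorphisms, which are defined with coherent sheaves on abelian varieties. For a family of homomorphisms from the even theory, see Ballinger \cite{Bal}.

The closest earlier work is due to Daemi \cite{Dae}, who used abelian gauge theory to construct a spectral sequence from odd Khovanov homology to a module of rank $\det K$. It serves in place of a Lee deformation in \cite{SVZ}. Concordance homomorphisms from its version in characteristic $2$ are announced in \cite[Rem.~1]{Dae}, but we are not aware that their construction has appeared. Our spectral sequence should be regarded as an algebraic counterpart of Daemi's, although we do not prove or use a comparison. Line bundles on powers of an elliptic curve are also attached to linking matrices in \cite{GKMP}, and ribbon concordances in the odd theory are studied in \cite{MW}.

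The main difficulty is that the limit has dimension $\det K$, and concordance maps need not preserve its distinguished line. We show that they do preserve a cone. Farkas' lemma then turns the filtration level of this cone into a homomorphism, and this is where $E$ has to be real.

\section{Odd Khovanov homology in terms of Tait graphs}\label{sec:recap}

All link diagrams are oriented and connected, and are coloured so that the unbounded region is white. The Tait graph $G$ has a vertex for each black region and an edge for each crossing. We orient the edges arbitrarily. Set $\varepsilon_e=+1$ if the $0$-smoothing at $e$ joins the two black corners, and $\varepsilon_e=-1$ otherwise, and let $G_\pm$ be the corresponding sets of edges. These signs are not the signs of the crossings. We write $n_\pm$ for the numbers of positive and negative crossings.

A smoothing of the diagram corresponds to the spanning subgraph $S$ whose edges are the crossings at which black corners are joined. Its homological degree is $|G_+\setminus S|+|G_-\cap S|-n_-$. An edge of the hypercube removes an element of $G_+$ from $S$, or adds an element of $G_-$.

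We use the reduced complex of \cite[\S 4]{ORS} with real coefficients. It assigns to $S$ the exterior algebra $\ext W_S$, where $W_S$ is spanned by the differences of circles. A merge induces the quotient map. A split induces left multiplication by the difference of the two new circles, which are ordered by an arrow at the crossing. If $S$ has homological degree $h$, then $\ext^rW_S$ has quantum degree
\[
q=\dim W_S-2r+h+n_+-n_-.
\]
The two compositions around a face of the hypercube are non-zero, unless both split a circle and merge it back. In that case we call the face a \emph{ladybug}. There are two ladybug configurations in the oriented sphere, X and Y, which are exchanged by reversing one arrow. The edge maps are multiplied by signs so that all faces anticommute, and so that the product of the four signs is $+1$ on faces of type X and $-1$ on faces of type Y.

Put $U_S=\tilde H_0(S;\R)$ and $N_S=H_1(S;\R)$. An edge $e$ of $G$ has a boundary $\partial e\in U_S$, and for $e\in S$ we let $e^\ast\in N_S^\ast$ be the coefficient of $e$ in a cycle.

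\begin{lemma}\label{lm:graph}
There are identifications $W_S=U_S\oplus N_S^\ast$, and a choice of arrows, such that merges are the natural quotient maps, removing a bridge $e$ is multiplication by $\partial e$, and adding an edge $e$ which closes a cycle is multiplication by $e^\ast$.

The ladybugs are the faces from $S\cup e$ to $S\cup f$, where $e\in G_+$, $f\in G_-$, and $\partial f=\eta\,\partial e\neq0$ in $U_S$ with $\eta=\pm1$. One value of $\eta$ always gives type X, and the other type Y.
\end{lemma}

\begin{proof}
The circles are the edges of a tree, whose vertices are the components of $S$ and of its complement in the sphere. Sending a circle to its two adjacent components therefore identifies $W_S$ with $\tilde H_0(S)\oplus \tilde H_0(S^2\setminus S)$. The second summand is $N_S^\ast$ by Alexander duality. If a bridge $e$ is removed, the new circles border the same white region and the two ends of $e$. If $e$ closes a cycle, they border the same black region and the two sides of $e$. This gives the formulas, with each arrow obtained from the orientation of its edge by a fixed rule.

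Two bridges give two successive splits, and so do two edges which each close a cycle. So a ladybug removes a bridge $e$ of $S\cup e$, and adds an edge $f$ which closes a cycle in $S\cup e$ but not in $S$. The circle with its two oriented arcs is then determined by $\eta$ up to an orientation preserving diffeomorphism of the sphere, and changing $\eta$ reverses one arrow.
\end{proof}

Let $V$ be the set of vertices and $\Lambda=\Z^V/\Z(1,\ldots,1)$. Each edge gives a linear form $x_e\colon\Lambda\to\Z$, the difference of the coordinates at its ends. The \emph{Goeritz form} is
\[
Q(\lambda,\mu)=\sum_e\varepsilon_e\,x_e(\lambda)x_e(\mu),
\]
and we abbreviate $Q(\lambda)=Q(\lambda,\lambda)$. For a knot, $|\det Q|=\det K$ is odd. Call $e$ \emph{separating} if the oriented smoothing keeps its black corners apart. The sum of $\varepsilon_e$ over the separating edges is $|G_+|-n_+$, so the formula of Gordon and Litherland \cite{GL} reads
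\begin{equation}\label{eq:GL}
-\sigma(K)=\sign Q-|G_+|+n_+.
\end{equation}
Half the Alexander numbering of the black regions defines $w\in\Lambda$, with $x_e(w)=\pm1$ for separating edges and $x_e(w)=0$ otherwise. The direction of the link along the boundary of a black region changes exactly at the non-separating corners, so each vertex has an even number of these. Hence the sum of $x_e(\lambda)^2$ over the non-separating edges is always even, and $w$ is \emph{characteristic}, that is, $Q(w,\lambda)\equiv Q(\lambda)\bmod 2$.

\section{A substitute for the Lee deformation}\label{sec:lee}

Fix an elliptic curve $E$ over $\R$ with origin $o$. For a smooth projective variety $X$ over $\R$, let $\Perf_t(X)$ be the derived category of perfect complexes of graded $\cO_X[t]$-modules, where $t$ has degree $-1$. All functors are derived. We write $[1]$ for the cohomological shift and $\{1\}$ for the shift of the grading, $M\{1\}_k=M_{k-1}$. So multiplication by $t$ is a morphism $M\to M\{1\}$. A sheaf on $X$ gives an object generated in degree $0$, which we denote by the same letter. We write $\Fib$ for the mapping cone shifted by $[-1]$.

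Let $\delta$ be the skyscraper sheaf at $o$, let $\rho\colon\cO\to\delta$ be restriction, and let $\gamma\colon\delta\to\cO[1]$ be the connecting morphism of $0\to\cO\to\cO(o)\to\delta\to0$. Define objects of $\Perf_t(E)$ by
\begin{equation}\label{eq:cones}
\cL^+=\Fib\big(t\gamma\colon\delta\to\cO[1]\{1\}\big),\qquad
\cL^-=\Fib\big(t\rho\colon\cO\to\delta\{1\}\big).
\end{equation}
Concretely, $\cL^+$ is the module which is $\cO$ in degree $1$ and $\cO(o)$ in all degrees $\leq0$. Thus $\cL^+=I\otimes\cO(o)\{1\}$, where $I$ is the ideal of the point $(o,0)$ in the surface $E\times\operatorname{Spec}\R[t]$. Since $\delta^\vee=\delta[-1]$, we have
\begin{equation}\label{eq:dual}
\cL^-\cong(\cL^+)^\vee\{1\}.
\end{equation}
Both objects are invariant under inversion in $E$, and setting $t=1$ turns $\cL^\pm$ into $\cO(\pm o)$.

\begin{definition}
Let $A=\Lambda\otimes E=E^V/E$, and consider the $x_e$ as homomorphisms $A\to E$. We set
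\[
\cL_G=\Big(\bigotimes_e x_e^\ast\cL^{\varepsilon_e}\Big)\{-n_-\},\qquad C(G)=R\Gamma(A,\cL_G).
\]
Setting $t=1$ in $\cL_G$ gives a line bundle $L_G=\bigotimes_e x_e^\ast\cO(\varepsilon_eo)$. Let $F^k\subset H^\ast(A,L_G)$ be the image of the degree $k$ part of $H^\ast(C(G))$.
\end{definition}

The complex $C(G)$ is a finite direct sum of shifted copies of $\R[t]$ and of cones of $t^r\colon\R[t]\to\R[t]\{r\}$. So the $F^k$ form a finite descending filtration. The Bockstein spectral sequence for $t$ starts with $H^\ast(C(G)/t)$ and converges to $\bigoplus_k F^k/F^{k+1}$.

\begin{theorem}\label{thm:page}
The first page of this spectral sequence is isomorphic to the reduced odd Khovanov complex over $\R$. The grading $k$ is the homological degree $h$, and cohomological degree $n$ corresponds to
\[
q-2h=\rk\Lambda-2n-|G_+|+n_+.
\]
\end{theorem}

\begin{proof}
Put $\cO_S=\bigotimes_{e\in S}x_e^\ast\delta$, the structure sheaf of the derived fibre of $x_S=(x_e)_{e\in S}\colon A\to E^S$ over $0$. By (\ref{eq:cones}) the first page is $\bigoplus_S y_SH^\ast(\cO_S)$. Here $y_S$ is a product of anticommuting symbols $y_e$ of cohomological degree $1$, one for each $e\in S\cap G_-$. The summand for $S$ lies in the correct homological degree. The differential is the sum of the odd operators $y_e\rho_e$ for $e\in G_-\setminus S$ and $\gamma_e$ for $e\in G_+\cap S$, acting with Koszul signs.

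A spanning forest of $S$ gives coordinates in which $x_S$ becomes
\[
E^\alpha\times E^\beta\to E^\beta\times E^\nu,\qquad (z,z')\mapsto(z',0),
\]
where $\alpha=\dim U_S$ and $\nu=\dim N_S$. Therefore
\[
H^\ast(\cO_S)=H^\ast(E^\alpha,\cO)\otimes\Tor^{E^\nu}_{-\ast}(\R,\R)=\ext U_S\otimes\ext N_S
\]
as an algebra, with $U_S$ in degree $1$ and $N_S$ in degree $-1$. The generators do not depend on the forest. Indeed, $\partial e$ is the image of $x_e^\ast\gamma(1)\in H^1(A,\cO)$. An integral cycle $\zeta$ is a homomorphism $E^S\to E$ which kills the image of $A$, and its class is the pullback of a generator of $\Tor_1^E(\R,\R)$. We choose this generator so that the derived restriction of $\gamma$ to $o$ sends it to $1$.

For $e\notin S$, the map $\rho_e\colon H^\ast(\cO_S)\to H^\ast(\cO_{S\cup e})$ is the algebra map induced by the inclusion of graphs, and $\gamma_e\colon H^\ast(\cO_{S\cup e})\to H^{\ast+1}(\cO_S)$ is linear over $H^\ast(\cO_S)$ in the graded sense. We have $\gamma_e(1)=\partial e$. If $e$ is a bridge of $S\cup e$, then $\rho_e$ is onto, so $\gamma_e$ is multiplication by $\partial e$. Otherwise $\gamma_e(1)=0$, and there is a cycle $\zeta$ with $e^\ast(\zeta)=1$. Replacing the last coordinate of $E^S\times E$ by $\zeta$ commutes with the projection to $E^S$, fixes $0\times E$ pointwise, and turns $x_{S\cup e}$ into $(x_S,0)$. In these coordinates $\gamma_e$ is the identity of $\cO_S$ tensored with $\gamma|_o$. Hence $\gamma_e(\zeta)=1$, and $\gamma_e$ is contraction with $e^\ast$.

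Let $U_S$ act by multiplication and $N_S^\ast$ by contraction. Then $y_SH^\ast(\cO_S)$ is free over $\ext W_S$ on $m_S=y_Sv_S$, where $v_S$ generates the top exterior power of $H_1(S;\Z)$. The edge maps anticommute with $W_S$. A merge $S\to S'$ sends $m_S$ to $\pm m_{S'}$, and a split sends it to $\pm\xi m_{S'}$, with $\xi=\partial e$ or $e^\ast$ as in Lemma \ref{lm:graph}. So for $\omega\in\ext^rW_S$ the image of $\omega m_S$ is $\pm(-1)^r\omega m_{S'}$ or $\pm\xi\omega m_{S'}$. Multiply $\omega m_S$ by $(-1)^{r\kappa}$, where $\kappa$ is the number of merges on a path from the initial vertex of the hypercube to $S$. This removes the factor $(-1)^r$, and multiplies each split starting at $S$ by $(-1)^\kappa$. Now every edge map is a sign times the map from Section \ref{sec:recap}. All faces anticommute, since we have a complex.

It remains to check the ladybugs. Both splits of a ladybug start at the same vertex, so the factors $(-1)^\kappa$ cancel. In the notation of Lemma \ref{lm:graph}, let $\zeta$ be a cycle in $S\cup e\cup f$ with $f^\ast(\zeta)=1$, so that $e^\ast(\zeta)=-\eta$. Choose
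\[
m_{S\cup e}=m_S=y_Sv_S,\qquad m_{S\cup f}=y_fy_Sv_S,\qquad m_{S\cup e\cup f}=y_fy_S\zeta v_S.
\]
Both signs on the path through $S$ are $+1$. If $y_fy_S$ has degree $p$, the signs on the other path are $(-1)^p$ and $-(-1)^p\eta$. The product is $-\eta$. Rescaling $\ext^iU_S\otimes\ext N_S$ by $(-1)^i$ negates exactly the maps which remove a bridge, and changes this product to $\eta$. By Lemma \ref{lm:graph}, one of the two choices satisfies the rule for X and Y.

Finally, $y_S\ext^iU_S\otimes\ext^jN_S$ has $n=i-j+|S\cap G_-|$ and $r=i+\nu-j$. The formula for $q-2h$ follows from $\alpha-\nu=\rk\Lambda-|S|$.
\end{proof}

\section{Reidemeister moves}

Call an object of $\Perf_t(X)$ \emph{negligible} if multiplication by $t$ is the zero morphism on it. Write $M\sim M'$ if $M$ and $M'$ become isomorphic after adding negligible summands. This relation is preserved by tensor products, duals, pullbacks and proper pushforwards. Negligible summands do not affect the filtration $F$, or the spectral sequence from the second page on.

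\begin{lemma}\label{lm:R2}
There are negligible objects $\cN$ and $\cN'$ with
\[
\cL^+\otimes\cL^-\cong\cO\{1\}\oplus\cN,\qquad \cL^+\ast\cL^-\cong\delta[-1]\{1\}\oplus\cN',
\]
where $\ast$ denotes convolution on $E$.
\end{lemma}

\begin{proof}
By (\ref{eq:dual}) the tensor product is $R\mathcal{H}om(I,I)\{1\}$. As $I$ has rank $1$, the trace splits off $\mathcal{H}om(I,I)=\cO$. As $I$ has projective dimension $1$, the complement is a shift of $\mathcal{E}xt^1(I,I)\cong I/I^2$, which is killed by $t$.

The Fourier--Mukai transform $\Phi$ is an autoequivalence which turns convolution into tensor product, and has $\Phi(\delta)=\cO$ and $\Phi(\cO)=\delta[-1]$, see \cite{Muk}. Both $\rho$ and $\gamma$ span their groups of morphisms, so $\Phi(\cL^+)\cong\cL^-$ and $\Phi(\cL^-)\cong\cL^+[-1]$. The second statement now follows from the first.
\end{proof}

On Tait graphs of connected diagrams, the Reidemeister moves are the following operations and their inverses: deleting a loop or a pendant edge, deleting two parallel edges of opposite sign, contracting two edges of opposite sign at a bivalent vertex with distinct neighbours, and replacing a trivalent star whose signs are not all equal by a triangle. In the last move each side of the triangle has the opposite sign to the leg of the star which it faces.

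\begin{lemma}\label{lm:moves}
Let $G'$ be obtained from $G$ by one of these operations. Let $\pi\colon A\to A_0$ forget the coordinate of the vertex which disappears, if there is one, and let $i\colon A'\to A_0$ be the natural inclusion. Then $\pi_\ast\cL_G\sim i_\ast\cL_{G'}[m]$ for some $m\in\Z$.
\end{lemma}

\begin{proof}
A loop tensors $\cL_{G'}$ with $\cL^\pm|_o$, and a pendant edge contributes the factor $R\Gamma(E,\cL^\pm)$. From (\ref{eq:cones}) we get
\[
\cL^+|_o\sim\R[t],\quad \cL^-|_o\sim\R[t]\{1\},\quad R\Gamma(\cL^+)\sim\R[t]\{1\},\quad R\Gamma(\cL^-)\sim\R[t][-1].
\]
The shift $\{1\}$ occurs exactly when the $1$-smoothing has the extra circle, that is, when the crossing is negative. The two versions of the second move follow from Lemma \ref{lm:R2} and base change, since they remove one negative crossing.

The third move does not change $n_-$. By duality and base change it is enough to compare, on $E^3/E$ with coordinates $a,b,c$, the objects
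\begin{align*}
M_1&=\pi_\ast\big(\cL^+(v-a)\otimes\cL^+(v-b)\otimes\cL^-(v-c)\big),\\
M_2&=\cL^+(b-a)\otimes\cL^-(b-c)\otimes\cL^-(a-c).
\end{align*}
Here brackets denote pullback, and $\pi$ forgets $v$. Put $Z=\cL^+(b-a)\otimes\cL^-(b-c)$. Expand $\cL^+(v-b)$ in $M_1$ and $\cL^-(a-c)$ in $M_2$ using (\ref{eq:cones}). By the two parts of Lemma \ref{lm:R2} we get
\[
M_j\cong\Fib(tf_j),\qquad f_j\colon Z\to\delta(a-c)\{1\}\oplus\cN_j,
\]
with $\cN_j$ negligible. The second component of $tf_j$ is zero. By adjunction the first component of $f_j$ lies in
\[
\Hom(\cL^+\otimes\cL^-,\cO\{1\})=\R\oplus\Hom(\cN,\cO\{1\}),
\]
and the last summand is killed by $t$. So $M_j\sim\Fib(\lambda_jtf)$ for a fixed morphism $f$ and some $\lambda_j\in\R$. At $t=1$ both $M_j$ are line bundles; for $M_1$ this holds because we push forward a line bundle of degree $1$ on the fibres. Hence $\lambda_j\neq0$, and $M_1\sim M_2$.
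\end{proof}

\section{Positive theta functions}\label{sec:theta}

Let $\Lambda$ be any lattice with an integral symmetric form $Q$. Writing $Q=\sum\pm x_i^2$ with integral linear forms $x_i$, we get a symmetric line bundle $L_Q=\bigotimes x_i^\ast\cO(\pm o)$ on $A=\Lambda\otimes E$. By the theorem of the cube it only depends on $Q$. If $\det Q\neq0$, its cohomology has dimension $|\det Q|$, and is concentrated in the degree given by the number of negative eigenvalues of $Q$, see \cite[\S 16]{Mum}.

Let $D\subset\Lambda\otimes\Q/\Z$ be the group of elements $d$ of odd order with $Q(d,\Lambda)=0$ in $\Q/\Z$. If $\det Q$ is odd, then $D=\Lambda^\#/\Lambda$, where $\Lambda^\#$ is the dual lattice. For $d\in D$ and a period $\omega$ of $E$, translation by $d\otimes\omega\in A(\C)$ preserves the isomorphism class of $L_Q$ over $\C$. So it lifts to $L_Q$, uniquely up to a scalar.

There is a \emph{canonical lift}. Let $\iota$ be an involution of $L_Q$ covering inversion in $A$; it is unique up to sign. Exactly two lifts $\pm T$ satisfy $\iota T\iota=T^{-1}$. If $d$ has order $n$, then $T^n=\pm1$, so exactly one of them has odd order.

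Let $\omega_X$ be a primitive imaginary period and $\omega_Y$ a primitive real period of a real invariant differential on $E$. They span a subgroup of index $\ell\in\{1,2\}$ in the period lattice. Denote the canonical lifts of $d\otimes\omega_X$ and $d\otimes\omega_Y$ by $X_d$ and $Y_d$. The commutator of two lifts is given by the Riemann form \cite[\S\S 23--24]{Mum}. So $X$ and $Y$ are actions of $D$ on $H^\ast(A,L_Q)\otimes\C$, and
\begin{equation}\label{eq:heis}
X_dY_{d'}=\exp\big(\pm2\pi i\,\ell\,Q(d,d')\big)\,Y_{d'}X_d,
\end{equation}
with a fixed sign. Complex conjugation commutes with $Y_d$ and turns $X_d$ into $X_{-d}$.

Assume that $\det Q$ is odd, and write $\Theta(\Lambda)=H^\ast(A,L_Q)$. The pairing in (\ref{eq:heis}) is non-degenerate, so $Y$ permutes the eigenspaces of $X$ freely and transitively, and they are all lines. The line fixed by $X$ is real. Choose a real generator $\theta_0$ of it. Then the vectors
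\[
\theta_d=Y_d\theta_0,\qquad d\in D,
\]
form a basis of the real vector space $\Theta(\Lambda)$, which is well defined up to a common factor.

\begin{definition}
The \emph{positive cone} is
\[
\cP=\Big\{\sum_{d\in D}a_d\theta_d\ \Big|\ a_d\geq0\text{ for all }d,\ a_0>0\Big\}.
\]
It is well defined up to sign. A linear map is called \emph{positive} if it sends $\cP$ into $\cP$ or into $-\cP$.
\end{definition}

For an orthogonal sum of two lattices, $\Theta$ is the tensor product, and the $\theta_d$ form the product basis.

\begin{lemma}\label{lm:isogeny}
Let $\det Q$ be odd, and let $\Lambda'\subset\Lambda$ have odd index. Then pullback along the isogeny $f\colon\Lambda'\otimes E\to\Lambda\otimes E$ is a positive map $\Theta(\Lambda)\to\Theta(\Lambda')$.
\end{lemma}

\begin{proof}
The map $f^\ast$ is injective, as we are in characteristic $0$. Consider the subgroups $M_0=\Lambda/\Lambda'$ and $M=\Lambda^\#/\Lambda'$ of $D'=(\Lambda')^\#/\Lambda'$, which are annihilators of each other. Canonical lifts pull back to canonical lifts, so $f^\ast$ intertwines $X_d$ and $Y_d$ for $d\in M$ with the operators of the image of $d$ in $D=M/M_0$. Since $f^\ast\theta_0$ is fixed by $X_M$, it is a combination of the $\theta'_d$ with $d\in M_0$. Since it is fixed by $Y_{M_0}$, all coefficients equal the same number $\lambda\neq0$. Applying $Y$ shows that $f^\ast\theta_d$ is $\lambda$ times the sum of the $\theta'_{d'}$ with $d'\in M$ lying over $d$.
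\end{proof}

Call a Tait graph $G$ \emph{admissible} if the form induced on $\bar\Lambda=\Lambda/\rad Q$ has odd determinant. The bundle $L_G$ is pulled back from $\bar\Lambda\otimes E$, so its lowest non-zero cohomology group is $\Theta(\bar\Lambda)$. We denote this group by $\Theta(G)$. It carries the filtration $F$ and the cone $\cP$. The operators $X$ and $Y$ act on it through the surjection $D\to\bar\Lambda^\#/\bar\Lambda$.

\begin{lemma}\label{lm:invariance}
If $G$ is admissible and $G'$ differs from it by a Reidemeister move, then $G'$ is admissible, and there is an isomorphism $\Theta(G)\cong\Theta(G')$ which identifies the filtrations and, up to sign, the cones.
\end{lemma}

\begin{proof}
The two Goeritz forms differ by a unimodular orthogonal summand, which gives the first statement. We may therefore assume the situation of Lemma \ref{lm:moves}. Forgetting the vertex $v$ which disappears identifies $D$ with $D'$. Indeed, for a pendant edge or a star the equation $Q(d,v)=0$ determines the $v$-coordinate of $d$. For two edges in series it says that $d$ has the same coordinate at the two neighbours of $v$, and the equation at one of these determines the $v$-coordinate. In each case the remaining equations are those of $G'$.

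Lemma \ref{lm:moves} gives an isomorphism $\pi_\ast L_G\cong i_\ast L_{G'}[m]$, which identifies the filtrations on cohomology. Through it, a lift of a translation or of the inversion to $L_G$ induces a corresponding lift to $L_{G'}$, compatibly with composition. So canonical lifts induce canonical lifts, and the isomorphism on cohomology intertwines $X$ and $Y$.
\end{proof}

\section{The invariant}

\begin{definition}
Let $K$ be a knot with Tait graph $G$. We set
\[
h_E(K)=\max\{k\mid F^k\cap\cP\neq\emptyset\},\qquad s_E(K)=2h_E(K)-\sigma(K).
\]
\end{definition}

By Lemma \ref{lm:invariance} these are knot invariants, and they do not depend on the orientation. For $k=h_E(K)$ we have $F^k\neq F^{k+1}$. Also, $\Theta(G)$ lies in cohomological degree $(\rk\Lambda-\sign Q)/2$. So Theorem \ref{thm:page} and (\ref{eq:GL}) give Theorem \ref{thm:main}(1).

\begin{lemma}\label{lm:mirror}
If $\overline K$ is the mirror of $K$, then $h_E(\overline K)=-h_E(K)$.
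\end{lemma}

\begin{proof}
The graph $\overline G$ is obtained by changing all signs, so $\cL_{\overline G}\cong\cL_G^\vee$ by (\ref{eq:dual}). By Serre duality $C(\overline G)$ is the $\R[t]$-dual of $C(G)$, up to a cohomological shift. Comparing free summands, we see that $\Theta(\overline G)$ is dual to $\Theta(G)$, and that $F^k\Theta(\overline G)$ is the annihilator of $F^{1-k}\Theta(G)$. The pairing is invariant under $X$ and $Y$, so the two bases are dual up to a common factor. We identify both spaces with $\R^D$.

For a subspace $B\subset\R^D$, exactly one of $B$ and $B^\perp$ meets $\cP$. They cannot both do so, as two elements of $\cP$ have positive inner product. If $B$ misses $\cP$, then $-\theta_0$ pairs non-negatively with $B\cap\R_{\geq0}^D$. By Farkas' lemma we can write $-\theta_0=b+r$ with $b\in B^\perp$ and $r\in\R^D_{\geq0}$, and then $-b\in\cP$.

Hence $k\leq h_E(\overline K)$ if and only if $1-k>h_E(K)$.
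\end{proof}

\begin{lemma}\label{lm:sum}
We have $h_E(K\#K')=h_E(K)+h_E(K')$.
\end{lemma}

\begin{proof}
The connected sum has the one-point union of the two graphs as a Tait graph, and its complex is $C(G)\otimes_{\R[t]}C(G')$. Since $F^k\otimes F^{k'}\subset F^{k+k'}$ and $\cP\otimes\cP\subset\cP$, we get $h_E(K\#K')\geq h_E(K)+h_E(K')$. The same inequality for the mirrors gives equality by Lemma \ref{lm:mirror}.
\end{proof}

Next we describe the maps induced by bands. Assume that a knot $J$ is obtained from a link by surgery along $p$ disjoint oriented bands. Shrink each band by dragging one of its feet along its core. This only requires first and second Reidemeister moves which add crossings, so the diagram stays connected. We can let each band reach its other foot from either side of the strand. So we get a diagram of the link, with Tait graph $G_1$, in which every band is short and lies in a white region.

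Surgery produces a diagram of $J$ with the same crossings. Its black regions are discs, so its graph $G_2$ arises from $G_1$ by $p$ independent identifications of vertices. Thus $\Lambda_2\subset\Lambda_1$ has corank $p$, the form $Q_2$ is the restriction of $Q_1$, and $\cL_{G_2}$ is the restriction of $\cL_{G_1}$ to $A_2\subset A_1$. In particular, the restriction map
\begin{equation}\label{eq:restrict}
H^\ast(A_1,L_{G_1})\to H^\ast(A_2,L_{G_2})
\end{equation}
sends $F^k$ into $F^k$.

\begin{theorem}\label{thm:concordance}
The invariants $h_E$ and $s_E$ are homomorphisms on $\mathcal{C}$.
\end{theorem}

\begin{proof}
First assume that $J$ is obtained from the split union of $K$ and a $p$-component unlink by $p$ oriented bands. Let $G$ be a Tait graph of $K$. The split union has a connected diagram whose graph $G_0$ consists of $G$ and $p$ new vertices, each joined to $G$ by two parallel edges of opposite sign. By Lemma \ref{lm:R2}, $\cL_{G_0}$ is equivalent to the pullback of $\cL_G$ to $A\times E^p$. So $G_0$ is admissible, its radical has rank $p$, and $\Theta(G_0)=\Theta(G)$ with the same filtration and cone.

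Pass to $G_1$ and $G_2$ as above. By Lemma \ref{lm:invariance} we can identify $\Theta(G_1)$ with $\Theta(G)$. The map $\Lambda_2\to\bar\Lambda_1$ preserves the forms, both lattices have the same rank, and $\det Q_2$ is odd. Hence it is an inclusion of odd index. On $\Theta(G_1)$ the map (\ref{eq:restrict}) is the pullback along the corresponding isogeny. It is positive by Lemma \ref{lm:isogeny}, so $h_E(J)\geq h_E(K)$. Applying this to the mirrors gives $h_E(J)=h_E(K)$.

By the normal form for cobordisms \cite{KSS}, for any two concordant knots there is a knot $J$ which is obtained from each of them in this way. So $h_E$ is a concordance invariant, and it is additive by Lemma \ref{lm:sum}.
\end{proof}

\section{Rectangular curves}

In this section $E$ is rectangular, and we prove Theorem \ref{thm:main}(2). After rescaling we have $E(\C)=\C/(\Z+\tau\Z)$ with $\tau\in i\R_{>0}$, and we may take $\omega_X=1$ and $\omega_Y=\tau$. Write $\ee(x)=\exp(2\pi ix)$, and let
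\[
\vartheta(x)=\sum_{k\in\frac12+\Z}\ee\big(\tau k^2/2+k(x+\tfrac12)\big)
\]
be the theta function which vanishes at $o$. The sections of $L_Q$ are the holomorphic functions on $\Lambda\otimes\C$ which satisfy
\[
f(z+\mu)=(-1)^{Q(\mu)}f(z),\qquad f(z+\tau\mu)=(-1)^{Q(\mu)}\ee\big(-\tau Q(\mu)/2-Q(\mu,z)\big)f(z)
\]
for all $\mu\in\Lambda$.

\begin{lemma}\label{lm:fourier}
Let $Q$ be positive definite of odd determinant, and let $w\in\Lambda$ be characteristic. Up to a common complex factor,
\[
\theta_d(z)=\sum_{\lambda\in d+w/2+\Lambda}\ee\big(\tau Q(\lambda)/2+Q(\lambda,z+w/2)\big).
\]
\end{lemma}

\begin{proof}
These series are sections of $L_Q$. Since $D$ has odd order, we can represent $d$ by a vector in $2\Lambda^\#$. The operators
\[
f(z)\mapsto f(z+d),\qquad f(z)\mapsto\ee\big(\tau Q(d)/2+Q(d,z)\big)f(z+\tau d)
\]
are additive in $d$, are trivial for $d\in2\Lambda$, and are inverted by $z\mapsto-z$. So they are $X_d$ and $Y_d$. As $Q(d,w/2)$ is an integer, the first fixes the series for $0$, and the second sends it to the series for $d$.
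\end{proof}

Notice that $\ee(\tau x)$ is a positive real number for all $x\in\R$.

\begin{theorem}
If $K$ is alternating, then $h_E(K)=0$.
\end{theorem}

\begin{proof}
By choosing the unbounded region suitably, we get a diagram with all $\varepsilon_e=+1$. Then $Q$ is positive definite, and the separating edges are the negative crossings. Orient them so that $x_e(w)=1$. Let $Q'$ be the sum of the $x_e^2$ over the other edges. This form is even, and has $w$ in its radical. Consider the section
\[
f(z)=\prod_{e\text{ separating}}\vartheta(x_e(z))\cdot\sum_{\lambda\in\Lambda/\rad Q'}\ee\big(\tau Q'(\lambda)/2+Q'(\lambda,z)\big)
\]
of $L_G$. Each of the $n_-$ factors $\vartheta$ is a section of the degree $1$ part $\cO$ of $\cL^+$. The last factor is a section of $L_{Q'}$, the tensor product of the degree $0$ parts for the other edges. So $f\in F^0\otimes\C$.

As a Fourier series in $z+w/2$, the function $f$ has non-negative coefficients, and the frequency $Q(w/2,\cdot)$ occurs. By Lemma \ref{lm:fourier} a multiple of $f$ lies in $\cP$. Hence $h_E(K)\geq0$, and the same holds for the mirror.
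\end{proof}

\begin{theorem}\label{thm:genus}
If $K_1$ and $K_2$ are joined by a connected oriented cobordism of genus $g$, and $\sigma(K_2)-\sigma(K_1)=2g$, then $h_E(K_1)\leq h_E(K_2)$.
\end{theorem}

\begin{proof}
By the normal form \cite{KSS} and Theorem \ref{thm:concordance} we may assume that $K_2$ is obtained from $K_1$ by $2g$ bands. Choose $G_1$ and $G_2$ as for (\ref{eq:restrict}), and let $\Lambda^\perp$ be the orthogonal complement of $\Lambda_2$ in $\Lambda_1$. It has rank $2g$, and it is positive definite by (\ref{eq:GL}). The numbers $x_e(w)$ only depend on the orientations at the crossings, so the characteristic vector $w$ of $G_1$ lies in $\Lambda_2$. Hence $\Lambda^\perp$ is even. The index of $\Lambda_2\oplus\Lambda^\perp$ in $\Lambda_1$ divides $\det Q_2$, so this index and the determinant of $\Lambda^\perp$ are odd.

Now (\ref{eq:restrict}) factors as
\[
\Theta(\Lambda_1)\to\Theta(\Lambda_2)\otimes\Theta(\Lambda^\perp)\to\Theta(\Lambda_2),
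\]
where the second map evaluates at the origin of $\Lambda^\perp\otimes E$. The first map is positive by Lemma \ref{lm:isogeny}. The second is positive since the series in Lemma \ref{lm:fourier}, for $\Lambda^\perp$ and the characteristic vector $0$, all have positive value at $z=0$.
\end{proof}

\section{Three strand pretzel knots}

For $c\geq2$ let $G$ have three vertices, with coordinates $0$, $u$ and $v$. We join $0$ to $u$ by $2c-1$ edges of sign $+1$, join $0$ to $v$ by $2c+1$ edges of sign $+1$, and join $u$ to $v$ by $c$ edges of sign $-1$. This is a Tait graph of the pretzel knot $K_c=P(2c-1,2c+1,-c)$, and
\[
Q=(c-1)u^2+2c\,uv+(c+1)v^2
\]
has determinant $-1$. So $\Theta(G)=H^1(A,L)$ is a line, where $A=E^2$ and $L=L_G$. Therefore $h_E(K_c)$ is the largest $k$ with $F^k\neq0$.

If $c$ is odd, then $Q$ is even, so $w\in2\Lambda$ and no edge is separating. In this case $n_+=4c$, and $K_c$ has genus $1$, trivial Alexander polynomial and signature $0$. So the next theorem contains Theorem \ref{thm:main}(3).

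\begin{theorem}\label{thm:pretzel}
We have $h_E(K_c)\leq n_+$, with equality if and only if
\[
p_c(E)=(e_1-e_2)^c+(e_2-e_3)^c+(e_3-e_1)^c
\]
is non-zero.
\end{theorem}

\begin{proof}
We first simplify the parallel edges. The ideal $I$ is locally generated by a regular sequence of length $2$, so its derived symmetric power is the ordinary power $I^a$. Hence $(\cL^+)^{\otimes a}$ has the direct summand $\cL_a^+=I^a\otimes\cO(ao)\{a\}$, and the complement vanishes after inverting $t$. The same holds for the summand $\cL_a^-=(\cL_a^+)^\vee\{a\}$ of $(\cL^-)^{\otimes a}$. We can therefore calculate $F$ from
\begin{equation}\label{eq:small}
\cL^+_{2c-1}(u)\otimes\cL^+_{2c+1}(v)\otimes\cL^-_c(u-v)\{-n_-\}.
\end{equation}
The module $\cL_a^+$ is an iterated extension of the submodule $\cO\{a\}$ and of $\delta\{a-1\},\ldots,\delta\{0\}$. So its top degree is $a$, and its part in this degree is $\cO\subset\cO(ao)$. Dually, the top degree of $\cL_a^-$ is $a$, and its part in this degree is $\delta[-1]$. It maps to $\cO(-ao)$ by the dual of the surjection $\cO(ao)\to\delta$.

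Let $\Delta=\{u=v\}$. It follows that (\ref{eq:small}) vanishes in degrees above $5c-n_-=n_+$, and is $\cO_\Delta[-1]$ in degree $n_+$. By Serre duality, $F^{n_+}\neq0$ if and only if the composition
\begin{equation}\label{eq:leading}
L^{-1}\subset\cO(c\Delta)\to\cO_\Delta
\end{equation}
is non-zero on $H^1$. In uniformizing coordinates, the last map takes the coefficient of $(u-v)^{-c}$. We can test this over $\C$.

Let $B=\{u+v=0\}$, parametrized by $z\mapsto(z,-z)$. The restriction of $L^{-1}$ to $B$ is given by the divisor $cE[2]-4c\,o$, so it is trivialized by the function $\wp'(z)^{-c}$. The bundle $\cO(B)|_B$ is trivialized by $1/(u+v)$. Their product is a section of $L^{-1}(B)|_B$. Let $\chi\in H^1(A,L^{-1})$ be its image under the connecting map of
\[
0\to L^{-1}\to L^{-1}(B)\to L^{-1}(B)|_B\to0.
\]
The form $(u+v)^2-Q$ has determinant $-1$, so $L^{-1}(B)$ has no sections. Hence $\chi\neq0$, and it spans $H^1(A,L^{-1})$.

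The curves $B$ and $\Delta$ meet transversally in the four points $(\omega,\omega)$ with $\omega\in E[2]$. So the image of $\chi$ under (\ref{eq:leading}) is represented by simple principal parts at these points, and its class in $H^1(\Delta,\cO)\cong\C$ is the sum of their residues. Along $B$, the local equation $u-v$ of $\Delta$ equals $2(z-\omega)$. So the coefficient of $(u-v)^{-c}$ in $\wp'(z)^{-c}$ is $(2/\wp''(\omega))^c$ for $\omega\neq o$, and it is zero for $\omega=o$. The residue of $1/(u+v)$ along $\Delta$ is $1/2$ at each point. Thus the image of $\chi$ is a non-zero multiple of
\[
\sum_{i=1}^3\wp''(\omega_i)^{-c},
\]
where $\omega_1,\omega_2,\omega_3$ are the points of order $2$.

After an affine change of the $e_i$, which does not affect the vanishing of $p_c(E)$, we have $e_i=\wp(\omega_i)$ and $\wp''(\omega_1)=2(e_1-e_2)(e_1-e_3)$. Therefore
\[
\frac1{\wp''(\omega_1)}=\frac{e_2-e_3}{-2(e_1-e_2)(e_2-e_3)(e_3-e_1)},
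\]
and similarly after cyclic permutations. So the sum is a non-zero multiple of $p_c(E)$.
\end{proof}

\begin{example}
For $c=2$ all crossings are negative, and $K_2$ is the mirror of the torus knot $T(3,5)$. We have $p_2(E)=0$ exactly when $j(E)=0$. So $s_E(T(3,5))$ agrees with the Rasmussen invariant $8$ if $j(E)\neq0$, and is larger if $j(E)=0$. Since $T(3,5)$ has genus $4$ and signature $-8$, Theorem \ref{thm:genus} does not extend to all real curves.
\end{example}

\begin{corollary}\label{cor:rank}
Every $s_E$ is unbounded on knots of genus $1$. The restrictions of the $s_E$ to the subgroup generated by the $K_c$ with $c$ odd span a group of infinite rank. Countably many of the $s_E$ split off a $\Z^\infty$-summand from the group of topologically slice knots.
\end{corollary}

\begin{proof}
For fixed $E$ and odd $c$, the numbers $p_c(E)$ satisfy a linear recursion which can be run backwards, and $p_3(E)=3(e_1-e_2)(e_2-e_3)(e_3-e_1)\neq0$. So infinitely many of them are non-zero, and for these $s_E(K_c)=8c$.

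For $\varphi\in(\pi/3,\pi/2)$ let $s_\varphi$ be the invariant of the real curve
\[
E_\varphi\colon\quad y^2=x\,(x^2+2x\sin\varphi+1).
\]
The roots of the cubic are $-ie^{-i\varphi}$, $ie^{i\varphi}$ and $0$, so for odd $c$ we get
\[
p_c(E_\varphi)=i^c\big(2\cos c\varphi-(2\cos\varphi)^c\big).
\]
Let $Z_c$ be the finite set of zeros of this function in $(\pi/3,\pi/2)$. On this interval $0<2\cos\varphi<1$, so the term in brackets has sign $(-1)^k$ at $\varphi=k\pi/c$. Hence $|Z_c|\to\infty$.

Choose $\varphi_0$ outside all of the $Z_c$. Inductively choose odd numbers $c_n$ and points $\varphi_n\in Z_{c_n}$ which do not lie in $Z_{c_m}$ for any $m<n$. By Theorem \ref{thm:pretzel}, $(s_{\varphi_n}-s_{\varphi_0})(K_{c_m})$ is zero for $m<n$ and non-zero for $m=n$. This proves the second statement.

The knots $K_{c_m}$ are topologically slice by Freedman's theorem \cite{FQ}. So the $s_{\varphi_n}$ map the group of topologically slice knots onto a countable subgroup of $\prod_n\Z$ of infinite rank. Countable subgroups of this product are free \cite{Spe}, so the map splits.
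\end{proof}

\end{document}
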